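\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\tn}{tn}
\DeclareMathOperator{\area}{area}

\begin{document}

\title[Total curvature and diameter]{Total curvature and diameter of curves in spaces of curvature bounded above}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed curve of diameter $D$ and total curvature $\tau$ in a
$\CAT(0)$ space has length at most $D\tau/2$. This sharp inequality,
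classical for plane curves, is new already in Euclidean $3$-space. The optimal
constant becomes $\tan(D/2)$ in $\CAT(1)$ spaces, and it becomes $\tanh(D/2)$
in $\CAT(-1)$ spaces precisely when $\cosh D\le 2$. As an application, the
average normal curvature of a closed Euclidean submanifold is at least $2/D$,
with equality in dimensions above one only for round spheres and Veronese
embeddings.
\end{abstract}

\maketitle

\section{Introduction}

This paper has two aims:
\begin{enumerate}
\item We determine how long a closed curve can be, given its \emph{diameter}
and its \emph{total curvature}. In Euclidean space of any dimension, and in
every $\CAT(0)$ space, nothing does better than a plane curve of constant
width. The corresponding statement is true under a positive curvature bound.
Under a negative bound it is true up to an explicit diameter, and false beyond
it.
\item We deduce a sharp lower bound for the \emph{average normal curvature} of
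a closed submanifold in terms of its extrinsic diameter, and identify the
extremal submanifolds of Euclidean space.
\end{enumerate}

The comparison geometry we need consists of Reshetnyak's majorization and
gluing theorems and the arm lemma. These are stated in the appendix. A reader
who cares only about Euclidean space can read Section~\ref{sec:total} and then
go to Section~\ref{sec:submanifolds}.

\subsection{Motivation}

A long curve in a small region has to bend. F\'ary \cite{Fa50} made this
quantitative: a closed plane curve of length $L$ and total curvature $\tau$ in
a disk of radius $R$ satisfies $L\le R\tau$. For space curves he lost a factor
$4/\pi$, which Chakerian removed in all dimensions \cite{Ch62,Ch64}. Dekster
\cite{De80} and Maneesawarng and Lenbury \cite{ML03} obtained sharp estimates
in terms of the radius under an upper curvature bound.

The problem is different if only the diameter $D$ is known, because a curve of
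diameter $D$ need not fit in a ball of radius $D/2$. The projection method of
F\'ary and Reshetnyak \cite{Fa50,Re57} gives, for closed curves in $\R^n$,
\[
L\le c_nD\tau,\qquad
c_n=\frac{\Gamma((n+1)/2)}{\sqrt\pi\,\Gamma(n/2)} .
\]
The value $c_2=1/2$ is sharp, since a convex curve of constant width $D$ has
length $\pi D$ by Barbier's theorem. But $c_3=2/\pi$, and $c_n\to\infty$.
Combining Chakerian's inequality with Jung's theorem gives the better constant
$\sqrt{n/(2n+2)}$, which is $0.612\ldots$ for $n=3$. In $\CAT(0)$ spaces, the
form of Jung's theorem in \cite{LS97} leads to $1/\sqrt2$. As far as we know,
these are the best constants available, and the optimal one has not been
determined in any dimension $n\ge3$. We show that it is always $1/2$.

Estimates of this kind also decide pursuit games. For that purpose Alexander,
Bishop and Ghrist \cite{ABG10} cut an arc in a $\CAT(0)$ space into pieces of
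total curvature at most $\pi/2$ and majorized each piece, which gives
$L\le\sqrt2\,(2\tau/\pi+1)D$. We use their technique of majorizing subarcs of
bounded total curvature. To reach the sharp constant, we take subarcs of total
curvature $\pi$ and average over all their positions.

When the curvature bound is not zero, this average is no longer available. We
replace it by a version of the classical central symmetrization of convex
curves, applied to a development that need not close up. The symmetrized curve
lies in a disk of radius $D/2$, and an integration by parts like Chakerian's
then applies. A negative bound requires a further step: polygons must first be
rounded outward, in the manner of spindle convexity \cite{BLNP07}. This
rounding respects the diameter only for small $D$, and that restriction turns
out to be exactly the necessary one.

\section{Total curvature and diameter}\label{sec:total}

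\subsection{Definitions}

\begin{definition}
The \emph{exterior angle} of a polygon at a vertex is $\pi$ minus the angle
between the two edges there. Consecutive vertices are always assumed distinct.
The \emph{total curvature} of a polygon is the sum of its exterior angles,
taken over the interior vertices for an arc and over all vertices for a closed
polygon. The total curvature $\tau$ of a general curve is the upper limit of
the total curvatures of inscribed polygons as their mesh tends to $0$. Here the
mesh is the largest diameter of a subarc between consecutive vertices, and
polygons inscribed in a closed curve are closed.
\end{definition}

For a piecewise $C^2$ curve in a Riemannian manifold, $\tau$ is the integral of
the curvature plus the sum of the exterior angles at the corners
\cite{ML03,CFM10}. We write $L$ for the length of a curve and $D$ for the
diameter of its image.

Let $M_K$ be the model plane of curvature $K$. Let $\sn$ solve $y''+Ky=0$ with
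$y(0)=0$ and $y'(0)=1$, and put $\cs=\sn'$ and $\tn=\sn/\cs$. Thus $\tn x$ is
$\tan x$, $x$ or $\tanh x$ for $K=1,0,-1$. We set $\pi/\sqrt K=\infty$ when
$K\le0$.

\subsection{The sharp inequality}

\begin{theorem}\label{thm:main}
Let $\gamma$ be a closed curve in a $\CAT(K)$ space. Assume $D<\pi/\sqrt K$ if
$K>0$, and $\cosh(\sqrt{-K}\,D)\le2$ if $K<0$. Then
\begin{equation}\label{eq:main}
L\le\tn(D/2)\,\tau .
\end{equation}
\end{theorem}

\begin{ex}\label{ex:sharp}
A circle of radius $D/2$ in $M_K$ gives equality. So does the \emph{Reuleaux
triangle} for $K\le0$, which bounds the intersection of the three disks of
radius $D$ about the vertices of an equilateral triangle of side $D$. Indeed,
let $\alpha$ be the angle of that triangle. Each of the three arcs has length
$\alpha\sn D$ and total curvature $\alpha\cs D$, and each corner has exterior
angle $\alpha$. Hence $L/\tau=\sn D/(1+\cs D)=\tn(D/2)$.
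\end{ex}

By rescaling, it suffices to treat $K=0,1,-1$. We do $K=0$ now, and the other
two cases in Sections~\ref{sec:positive} and~\ref{sec:negative}.

\subsection{Curves in $\CAT(0)$ spaces}

Here the method also gives sharp bounds for arcs and for polygons.

\begin{theorem}\label{thm:zero}
In a $\CAT(0)$ space:
\begin{enumerate}
\item[(a)] Every arc satisfies $L\le D(1+\tau/2)$.
\item[(b)] Every closed polygon with $n$ edges satisfies
$L\le2nD\sin\bigl(\tau/(4n)\bigr)$.
\item[(c)] Every closed curve satisfies $L\le D\tau/2$.
\end{enumerate}
\end{theorem}

\begin{ex}
A geodesic segment gives equality in (a). For a convex plane $n$-gon, (b) is
Reinhardt's inequality $L\le2nD\sin(\pi/2n)$ \cite{Re22}, with equality for
the regular $n$-gon when $n$ is odd.
\end{ex}

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
Consider a polygon whose vertices are pairwise at distance at most $D$. Let
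$e_i$ be its edge lengths, and choose $\theta_i$ so that
$\theta_{i+1}-\theta_i$ is the exterior angle between edges $i$ and $i+1$. Let
$h(x)=\cos x$ for $|x|\le\pi/2$ and $h(x)=0$ otherwise. We claim that
\begin{equation}\label{eq:window}
W(\varphi):=\sum_i e_i\,h(\theta_i-\varphi)\le D
\qquad\text{for all }\varphi\in\R .
\end{equation}

The edges with $|\theta_i-\varphi|<\pi/2$ form a subarc. Close it up by its
chord and apply Reshetnyak majorization. We obtain a convex polygonal arc in
$\R^2$ with the same edge lengths, the same chord length, and exterior angles
that are no larger. Its edge directions $\tilde\theta_i$ therefore satisfy
$|\tilde\theta_i-\tilde\theta_j|\le|\theta_i-\theta_j|$. Extend
$\theta_i\mapsto\tilde\theta_i$ to a $1$-Lipschitz function on $\R$, and let
$\tilde\varphi$ be its value at $\varphi$. Projecting the chord onto the
direction $\tilde\varphi$ gives
\[
D\ge\sum e_i\cos(\tilde\theta_i-\tilde\varphi)
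 \ge\sum e_i\cos(\theta_i-\varphi)=W(\varphi),
\]
where the sums run over the subarc. This proves \eqref{eq:window}.

For Part (a), it suffices to treat inscribed polygons. Normalize so that
$\theta_i\in[0,\tau]$. For $0\le\theta\le\pi/2$ we have
$\int_{-\infty}^0h(\theta-\varphi)\,d\varphi=1-\sin\theta\le h(\theta)$, and
for larger $\theta$ both sides vanish. The same holds at the other end of
$[0,\tau]$. Hence
\[
2=\int_\R h(\theta_i-\varphi)\,d\varphi
\le h(\theta_i)+h(\theta_i-\tau)+\int_0^\tau h(\theta_i-\varphi)\,d\varphi .
\]
Multiply by $e_i$, sum, and use \eqref{eq:window} to get $2L\le2D+D\tau$.

For Part (b), traverse the polygon periodically. Then $\tau>0$ by (a), and
$\theta_{i+n}=\theta_i+\tau$. So $W$ has period $\tau$, and its integral over a
period is $2L$. The points $\theta_i\pm\pi/2$ cut a period into $2n$ intervals,
possibly degenerate, of lengths $\delta_j\le\pi$. Inside each interval the
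edges that contribute to $W$ do not change, so
\[
W(\varphi)=\langle V,(\cos\varphi,\sin\varphi)\rangle,\qquad
V=\sum e_i(\cos\theta_i,\sin\theta_i).
\]
The vector $V$ is the chord of a plane polygonal arc that turns left through
less than $\pi$, and which is therefore convex. The arm lemma gives
$|V|\le D$. By concavity of the sine,
\[
2L\le\sum_{j=1}^{2n}2D\sin(\delta_j/2)\le4nD\sin\bigl(\tau/(4n)\bigr).
\]

Part (c) follows by applying (b) and $\sin x\le x$ to inscribed polygons.
\end{proof}

\section{Scalloped polygons}\label{sec:scallop}

In this section $K=\pm1$. We prove an estimate for polygons whose edges have
been replaced by arcs of constant curvature. Both remaining cases of
Theorem~\ref{thm:main} will be reduced to it.

\subsection{Chords and lenses}

Let $T,T'$ be unit vectors at points $x,x'$ of $M_K$, where the distance
$r=|xx'|$ lies in $(0,\pi/\sqrt K)$. Orient the chord from $x$ to $x'$. Let
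$\psi$ be the counterclockwise angle from $T$ to the chord, and $\psi'$ the
counterclockwise angle from the chord to $T'$. Suppose $x$ advances by $ds$
along $T$, while $T$ turns left by $d\theta$ relative to parallel transport.
Use $ds'$ and $d\theta'$ in the same way at $x'$. The Jacobi field of the
moving chord has normal components $-\sin\psi\,ds$ and $\sin\psi'\,ds'$ at its
ends. It follows that
\begin{equation}\label{eq:variation}
\begin{aligned}
dr&=-\cos\psi\,ds+\cos\psi'\,ds',\\
d\psi&=-d\theta+\frac{\cs r\,\sin\psi\,ds+\sin\psi'\,ds'}{\sn r},\\
d\psi'&=d\theta'-\frac{\sin\psi\,ds+\cs r\,\sin\psi'\,ds'}{\sn r}.
\end{aligned}
\end{equation}
Adding the last two equations gives
\begin{equation}\label{eq:sum}
d(\psi+\psi')=\bigl(d\theta'+K\tn(r/2)\sin\psi'\,ds'\bigr)
-\bigl(d\theta+K\tn(r/2)\sin\psi\,ds\bigr).
\end{equation}

Fix $k>0$. If $e<\pi/\sqrt K$ and $k\tn(e/2)<1$, a segment of length $e$ is the
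chord of an arc of constant curvature $k$ that meets it at an acute angle
$\lambda(e)$. We call the convex region between them the \emph{lens} on the
segment. Let $\ell(e)$ be the length of the arc and $A(e)$ the area of the
lens. Apply \eqref{eq:variation} with $x$ fixed, $x'$ running along the arc,
and $\psi=\psi'=\lambda$. Together with the Gauss--Bonnet formula, this gives
\begin{equation}\label{eq:lens}
\sin\lambda=k\tn(e/2),\qquad \frac{de}{d\ell}=\cos\lambda,\qquad
\frac{dA}{d\ell}=\frac{\sin^2\lambda}{k},\qquad 2\lambda=k\ell+KA .
\end{equation}

\subsection{The estimate}

Let $P$ be a closed polygon with at least two vertices in a $\CAT(K)$ space
$X$. Let $e_i$ be its edge lengths and $\epsilon_i$ the exterior angle between
edges $i-1$ and $i$. Assume that each edge has a lens.

\begin{definition}
Glue a separate lens to $X$ along each edge of $P$. The resulting space $X^*$
is $\CAT(K)$, and the arcs of the lenses form a closed curve $P^*$ in it, the
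\emph{scalloped polygon}. We say $P$ is \emph{$k$-bent} if
$\epsilon_i\ge\lambda(e_{i-1})+\lambda(e_i)$ for every $i$.
\end{definition}

\begin{prop}\label{prop:scallop}
Suppose $P$ is $k$-bent and $P^*$ has diameter at most $D$. Assume $D<\pi$ if
$K=1$, and $\tanh(D/2)<k$ if $K=-1$. Then
\[
\sum_i\ell(e_i)\le\tn(D/2)\Bigl(\sum_i\epsilon_i-K\sum_iA(e_i)\Bigr).
\]
\end{prop}

\begin{proof}
\emph{Step 1: Development.}
Let $c$ be the doubly infinite left-turning curve in $M_K$ that consists of
arcs of curvature $k$ with chords $e_i$, repeated periodically, and has
exterior angles
\[
\epsilon_i-\lambda(e_{i-1})-\lambda(e_i)\in[0,\pi)
\]
at the junctions. Shifting by one period is realized by an isometry of $M_K$.
By \eqref{eq:lens}, one period has length and total curvature
\[
L^*=\sum\ell(e_i),\qquad \tau^*=\sum\epsilon_i-K\sum A(e_i).
\]
We must show $L^*\le\tn(D/2)\,\tau^*$. The diameter bound enters through the
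following claim.
\begin{quote}
$(*)$ A convex subarc of $c$ of length less than $\pi/\sqrt K$ has chord at
most $D$.
\end{quote}

To prove $(*)$, inscribe in the subarc the convex polygonal arc whose vertices
are its two ends and the junctions between them. The corresponding points of
$P^*$ span a polygonal arc in $X^*$ with the same edge lengths. By the arm
lemma, it is enough to check that the angles in $X^*$ are no smaller.

Let $v$ be an interior vertex. Its two edges lie in consecutive lenses, and
make angles $\beta_1,\beta_2\ge0$ at $v$ with the chords of those lenses. The
angle in $M_K$ is $\beta_1+(\pi-\epsilon_i)+\beta_2\le\pi$. A path in $X^*$
from one lens to the other must leave the first through a point $m_1$ of its
chord and enter the second through a point $m_2$ of its chord. By hinge
comparison in $X$, the distance from $m_1$ to $m_2$ is at least the distance
between the corresponding points of $M_K$. So distances between points of the
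two edges are at least as large in $X^*$ as in $M_K$. Hence so is the angle at
$v$, and $(*)$ follows.

\emph{Step 2: Opposite points.}
Parametrize $c$ by $u=s+\theta$, where $s$ is arclength and $\theta$ is
accumulated turning. At a corner, the point rests while its tangent vector
rotates. For $u<u'$, let $r,\psi,\psi'$ be the quantities determined by the
tangent vectors at $u$ and $u'$. Keeping $u$ fixed, put
\[
G(u,u')=\int_u^{u'}\bigl(d\theta'+K\tn(r/2)\sin\psi'\,ds'\bigr),
\]
with the second term read as $0$ when $r=0$. The function $G$ is continuous in
$(u,u')$ as long as $r<\pi/\sqrt K$ over the range of integration. Until the
moving point leaves $c(u)$, we have $G<\pi$, since corners have exterior angle
less than $\pi$. After it leaves, $G=\psi+\psi'$ by \eqref{eq:sum}, for as long
as $r>0$.

Let $I$ be the maximal open interval of parameters $u'$, beginning when the
point leaves $c(u)$, on which $0<r<\pi/\sqrt K$ and $G<\pi$. The angle $\psi'$
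is positive at the start of $I$. It stays positive, because by
\eqref{eq:variation} its derivative would be positive at a zero. The polar
angle $\psi$ starts from a nonnegative value, and increases strictly with $s'$
while $0<\psi'<\pi$. Since $G<\pi$, we conclude that $\psi,\psi'\in(0,\pi)$
throughout $I$.

For $u'\in I$, the subarc from $u$ to $u'$ is thus a polar graph about $c(u)$
over an angle less than $\pi$. With its chord it forms a simple closed
left-turning curve, so it is convex. If $K=1$, join the subarc to its image
under the half-turn about the midpoint of the chord. The result is a closed
convex curve, since its two new interior angles are at most $G<\pi$. As it
contains arcs of positive curvature, its length is less than $2\pi$, and so the
subarc has length less than $\pi$. For both values of $K$, then, $(*)$ gives
\[
r\le D\quad\text{on }I .
\]

On the arcs of $c$ we have $d\theta'=k\,ds'$. Our assumptions on $D$ therefore
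bound $\partial G/\partial u'$ below by a positive constant on $I$. Hence $I$
has a finite right endpoint $\sigma(u)$. There $r\le D$, and also $r>0$: a
return to $c(u)$ would force $\psi'\to\pi$, with $\psi$ positive and
increasing, contrary to $G<\pi$. It follows that $\sigma(u)$ is the first
parameter at which $G(u,\cdot)=\pi$.

Near $(u,\sigma(u))$, equation \eqref{eq:sum} shows that $G$ increases in $u'$
and decreases in $u$, with one-sided derivatives bounded away from zero. So the
first hitting time $\sigma$ is continuous and strictly increasing. It is
piecewise $C^1$ by the implicit function theorem, and it commutes with the
shift of $u$ by one period.

\emph{Step 3: Symmetrization.}
Along the graph $u'=\sigma(u)$, put
\[
\rho=r/2,\qquad dS=ds+ds',\qquad d\Theta=d\theta+d\theta' .
\]
Then $0<\rho\le R:=D/2$ and $d\Theta\ge k\,dS\ge0$. Over one period, $dS$ and
$d\Theta$ have integrals $2L^*$ and $2\tau^*$. Since $\psi'=\pi-\psi$,
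equations \eqref{eq:variation} become
\[
2\,d\rho=-\cos\psi\,dS,\qquad
2\,d\psi=-d\Theta+\frac{\sin\psi}{\tn\rho}\,dS .
\]
These are the equations of a single curve at distance $\rho$ from a fixed
point, with arclength $S/2$ and turning $\Theta/2$. They give
\[
d(2\sn\rho\,\cos\psi)=-\cs\rho\,dS+\sn\rho\,\sin\psi\,d\Theta .
\]
The left side has integral zero over a period. Therefore
\begin{equation}\label{eq:period}
\int\bigl(\cs\rho\,dS-\sn\rho\,d\Theta\bigr)\le0 .
\end{equation}

Finally, we have
\begin{equation}\label{eq:enlarge}
(\cs R-\cs\rho)\,dS\le(\sn R-\sn\rho)\,d\Theta .
\end{equation}
For $K=1$ the left side is nonpositive and the right side nonnegative, because
$\rho\le R<\pi/2$. For $K=-1$, use $d\Theta\ge k\,dS$ and
\[
\cosh R-\cosh\rho=\tanh\Bigl(\frac{R+\rho}2\Bigr)(\sinh R-\sinh\rho)
\le k\,(\sinh R-\sinh\rho).
\]
Adding the integral of \eqref{eq:enlarge} to \eqref{eq:period} gives
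$L^*\cs R\le\tau^*\sn R$.
\end{proof}

\section{Positive curvature bounds}\label{sec:positive}

When $K=1$, Proposition~\ref{prop:scallop} puts no lower bound on $k$, so the
lenses may be as thin as we please.

\begin{proof}[Proof of Theorem~\ref{thm:main} for $K=1$]
Inscribe in $\gamma$ a closed polygon $P$ of mesh $\mu$, where
$D_1:=D+2\mu<\pi$. Then $P$ has diameter at most $D_1$. A local geodesic of
length at most $\pi$ is a geodesic. Hence every locally geodesic subarc of $P$,
traversed periodically, is a geodesic of length less than $\pi$. We may
therefore discard the vertices with exterior angle $0$, and at least two
vertices remain.

For all small $k$, the polygon $P$ is now $k$-bent. As $k\to0$, we have
$\ell(e_i)\to e_i$ and $A(e_i)\to0$, and the diameter of $P^*$ is at most
$D_1+o(1)$. Proposition~\ref{prop:scallop} gives
\[
\sum e_i\le\tan(D_1/2)\sum\epsilon_i .
\]
Let $\mu\to0$.
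\end{proof}

\begin{ex}
No estimate is possible when $D=\pi$, since a great circle of the unit sphere
has total curvature zero.
\end{ex}

\section{Negative curvature bounds}\label{sec:negative}

Let $K=-1$ and $D>0$, and put $t=\tanh(D/2)$. Since $\coth D=(1+t^2)/(2t)$,
\begin{equation}\label{eq:threshold}
\cosh D\le2\iff t^2\le\tfrac13\iff 2t\le\coth D .
\end{equation}
Assume these conditions, and use lenses of curvature $k=2t$. For $e\le D$ we
have $k\tanh(e/2)\le2/3$. So the lens exists, and $\lambda(e)<\pi/4$.

Define $w(e)=\ell(e)-tA(e)$ for $0\le e\le D$. By \eqref{eq:lens},
\[
w(0)=0,\qquad
w'(e)=\frac{1-\frac12\sin^2\lambda}{\cos\lambda}
=\frac12\Bigl(\cos\lambda+\frac1{\cos\lambda}\Bigr).
\]
Thus $w$ is increasing and convex, and $w(e)\ge e$.

Two lemmas prepare a polygon for Proposition~\ref{prop:scallop}. The first lets
us delete the vertices at which it fails to be $k$-bent. The second controls
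the diameter.

\begin{lemma}\label{lem:delete}
Let $\triangle avb$ be a triangle in $M_{-1}$, possibly degenerate, with sides
at most $D$. If its exterior angle at $v$ is less than
$\lambda(|av|)+\lambda(|vb|)$, then
\[
w(|av|)+w(|vb|)-t\area(\triangle avb)\le w(|ab|).
\]
\end{lemma}

\begin{proof}
Fix $a$ and $b$. Write $J(v)$ for the left side and $\epsilon(v)$ for the
exterior angle at $v$, and put $\lambda_1=\lambda(|av|)$ and
$\lambda_2=\lambda(|vb|)$. Whenever $\epsilon\le\lambda_1+\lambda_2$, the angle
at $v$ is obtuse, so that $|av|,|vb|<|ab|$.

If $v$ lies on the segment $ab$, then $J(v)\le w(|ab|)$, because $w$ is convex
and $w(0)=0$. Otherwise $v$ belongs to the bounded open set $U$ of points, on
one side of the line $ab$, with $|av|,|vb|<|ab|$ and
$\epsilon<\lambda_1+\lambda_2$.

The function $J$ is continuous on $\overline U$ and subharmonic in $U$. Indeed,
the Laplacian of $w$ composed with a distance function $r$ is
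$w''+w'\coth r\ge0$. The area is harmonic in $v$, since it equals
$2|\arg(1-v\bar b)|$ in the Poincar\'e disk centered at $a$. By the maximum
principle, it suffices to bound $J$ on $\partial U$.

A point of $\partial U$ off the segment $ab$ satisfies
$\epsilon=\lambda_1+\lambda_2$. Place the lenses on $av$ and $vb$ outside the
triangle. Their arcs then join to form a single arc of curvature $k$ from $a$
to $b$. The angles of the triangle at $a$ and $b$ add up to at most
$\epsilon$. So the two equal angles between this arc and its chord add up to at
most $2(\lambda_1+\lambda_2)<\pi$, and the arc bounds the lens on $ab$. That
lens is the union of the triangle and the two smaller lenses. Hence
$J(v)=w(|ab|)$.
\end{proof}

\begin{lemma}\label{lem:diameter}
If the vertices of a closed polygon $P$ in a $\CAT(-1)$ space are pairwise at
distance at most $D$, then $P^*$ has diameter at most $D$.
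\end{lemma}

\begin{proof}
First we show that a closed disk $B\subset M_{-1}$ of radius $D$ that contains
$a$ and $b$, where $0<|ab|\le D$, contains both lenses on $ab$. Let $C$ be a
circle of radius $D$ through $a$ and $b$. The points of $C$ outside $B$ are
those nearer to the center of $C$ than to the center of $B$. Unless
$C=\partial B$, they form an arc longer than a semicircle, and this arc avoids
$a$ and $b$. So $B$ contains the minor arc of $C$ from $a$ to $b$, and by
convexity the region between that arc and its chord. This region contains the
lens on that side, since $k\le\coth D$ by \eqref{eq:threshold}.

Now let $p\in P^*$ lie on the lens glued along the edge $ab$. Let $q$ be a
point of $X$ or of another lens, with $d(q,a),d(q,b)\le D$. We claim
$d(p,q)\le D$. Draw the lens in $M_{-1}$, and draw a comparison triangle
$\triangle ab\tilde q$ for $\triangle abq$ on the other side of $ab$. For every
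$m$ on the segment $ab$,
\[
d(p,q)\le|pm|+|m\tilde q| .
\]
If the segment $p\tilde q$ meets the segment $ab$, we get
$d(p,q)\le|p\tilde q|\le D$ by the first paragraph.

Otherwise we may assume $\angle pab+\angle ba\tilde q>\pi$. Prolong $pa$ beyond
$a$ to a point $q'$ with $|aq'|=|a\tilde q|$. Then
$\angle baq'<\angle ba\tilde q$, so $|bq'|\le|b\tilde q|\le D$. The disk of
radius $D$ about $q'$ therefore contains the lens, and
\[
d(p,q)\le|pa|+|a\tilde q|=|pq'|\le D .
\]

Taking $q$ to be a vertex, the claim shows that every point of $P^*$ is within
$D$ of every vertex. A second application bounds the distance between points of
$P^*$ on different lenses. Two points on the same arc are no farther apart than
its ends.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $K=-1$]
For a closed polygon $P$ with vertices on $\gamma$, put
\[
\Lambda(P)=\sum w(e_i)-t\sum\epsilon_i .
\]
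Since $w(e)\ge e$, it is enough to show $\Lambda(P)\le0$.

Suppose $a,v,b$ are consecutive vertices, and the exterior angle at $v$ is less
than $\lambda(d(a,v))+\lambda(d(v,b))$. Then $a\ne b$. Take a comparison
triangle for $\triangle avb$, with angles $\tilde\alpha,\tilde\beta$ at $a,b$
and exterior angle $\tilde\epsilon$ at $v$. Since $\tilde\epsilon$ is at most
the exterior angle of $P$ at $v$, Lemma~\ref{lem:delete} applies to it.

Deleting $v$ removes an exterior angle of at least $\tilde\epsilon$. By the
triangle inequality for angles, it raises the exterior angles at $a$ and $b$ by
at most $\tilde\alpha$ and $\tilde\beta$. So the total curvature drops by at
least $\tilde\epsilon-\tilde\alpha-\tilde\beta$, which is the area of the
comparison triangle. By Lemma~\ref{lem:delete}, the deletion does not decrease
$\Lambda$.

After finitely many deletions we reach a $k$-bent polygon; note that a polygon
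with two vertices is $k$-bent. By Lemma~\ref{lem:diameter}, and because
$k=2t>t$, Proposition~\ref{prop:scallop} applies to it. It gives
$\sum\ell(e_i)\le t\sum\epsilon_i+t\sum A(e_i)$, that is, $\Lambda\le0$.
\end{proof}

\begin{ex}\label{ex:threshold}
Inequality \eqref{eq:main} fails in the hyperbolic plane for every $D$ with
$\cosh D>2$. Start with the Reuleaux triangle of Example~\ref{ex:sharp}, for
which $L=t\tau$. Its arcs have curvature $k=\coth D$, and now $k<2t$. Replace a
short piece of one arc by its chord, of length $e$. The diameter is still $D$.
The length drops by $\ell-e$, and by Gauss--Bonnet the total curvature drops by
$A$. From \eqref{eq:lens},
\[
\frac{d}{d\ell}(\ell-e-tA)
=(1-\cos\lambda)\Bigl(1-\frac tk(1+\cos\lambda)\Bigr),
\]
which is negative for small $\lambda>0$. So the new curve has $L>t\tau$.
\end{ex}

\begin{remark}
We do not determine the optimal constant for $\CAT(-1)$ spaces when
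$\cosh D>2$. Such a space is also $\CAT(K)$ for the $K\in(-1,0)$ with
$\cosh(\sqrt{-K}\,D)=2$. Theorem~\ref{thm:main} then gives
\[
L\le\frac{D\tau}{\sqrt3\,\log(2+\sqrt3)}\le0.44\,D\tau .
\]
A segment traversed out and back has $L=D\tau/\pi$.
\end{remark}

\section{Submanifolds}\label{sec:submanifolds}

Let $M$ be a closed connected $m$-manifold, smoothly immersed in a Riemannian
manifold, and let $D$ be the diameter of its image. The \emph{normal curvature}
of a unit tangent vector $v$ is $\kappa(v)=|\II(v,v)|$. Let $\bar\kappa$ be its
average over the unit tangent bundle $SM$ with respect to Liouville measure.

Lower bounds for averaged curvature in terms of the radius of an enclosing ball
are classical \cite[\S28]{BZ88}. In terms of the diameter, Mendes \cite{Me25}
proved that $\max\kappa\ge1/\tn(D/2)$ in space forms, and classified the
equality cases. We replace the maximum by the average.

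\begin{theorem}\label{thm:sub}
Suppose the ambient manifold is $\CAT(K)$, and $D$ satisfies the hypothesis of
Theorem~\ref{thm:main}.
\begin{enumerate}
\item[(a)] We have $\bar\kappa\ge1/\tn(D/2)$.
\item[(b)] In Euclidean space, $\bar\kappa=2/D$ if and only if $M$ covers a
convex plane curve of constant width, a round sphere, or a Veronese embedding
of a projective space.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $g_s$ be the geodesic flow of $M$, and put
$\theta_v(s)=\int_0^s\kappa(g_yv)\,dy$. Traverse the geodesic of length $s>0$
in direction $v$ out and back. This closed curve has length $2s$ and total
curvature $2\theta_v(s)+2\pi$ in the ambient manifold. By
Theorem~\ref{thm:main}, or by Theorem~\ref{thm:zero}(c) when $K=0$,
\begin{equation}\label{eq:geodesic}
s\le\tn(D/2)\,(\theta_v(s)+\pi).
\end{equation}
Since the flow preserves Liouville measure, the average of $\theta_v(s)$ over
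$SM$ is $s\bar\kappa$. Letting $s\to\infty$ proves Part (a).

For Part (b), let $h$ be as in \eqref{eq:window} and put
\[
W(v)=\int_\R h(\theta_v(s))\,ds .
\]
Call the interval on which $|\theta_v|\le\pi/2$ the \emph{window} of $v$. By
\eqref{eq:geodesic}, windows have uniformly bounded length, so $W$ is
continuous. Let $T(s)$ be the unit tangent of the geodesic, viewed in Euclidean
space. On the window, $\langle T(s),v\rangle\ge\cos\theta_v(s)$. Hence $W(v)$
is at most the $v$-component of the chord of the window, and $W\le D$.

Substitute $z=g_sv$, and note that $\theta_v(s)=-\theta_z(-s)$. This gives
\[
\int_{SM}W\kappa
=\int_{SM}\int_\R h(\theta_z(-s))\,\kappa(g_{-s}z)\,ds\,dz
=2\operatorname{vol}(SM).
\]
So if $\bar\kappa=2/D$, then $W(v)=D$ whenever $\kappa(v)>0$. For such $v$ we
have $\langle T(s),v\rangle=\cos\theta_v(s)$ throughout the window. Thus on
each side of $s=0$, the curve $T$ runs monotonically along a great circle
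through $v$. The two circles agree, because $T'(0)\ne0$.

Along any geodesic, the values of $\theta$ at points with $\kappa>0$ are dense
in $\R$. The windows of nearby such points overlap in arcs of positive total
curvature. Therefore every geodesic of $M$ is a plane curve turning in one
direction.

For $m\ge2$ we invoke the classification of Little and Sakamoto
\cite{Li76,Sa77}. A closed connected immersed submanifold of Euclidean space,
of dimension at least two, all of whose geodesics are planar, covers a round
sphere or a Veronese embedding of a real, complex or quaternionic projective
space or of the Cayley plane. Conversely, the geodesics of each of these are
circles of a common radius $R$. So $\kappa=1/R$ and $D=2R$.

For $m=1$, take $\theta$ to be the direction of the tangent in the plane of the
curve. By continuity, for every $\varphi$, a chord from a point with
$\theta=\varphi-\pi/2$ to a point with $\theta=\varphi+\pi/2$ has component $D$
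in the direction $\varphi$. It therefore equals $D(\cos\varphi,\sin\varphi)$.
So $\theta$ determines the point, and the curve closes up when $\theta$
increases by $2\pi$. It is a convex curve of constant width $D$. The converse
is Barbier's theorem.
\end{proof}

\begin{cor}
Let $M$ be a closed connected surface immersed in a Euclidean space, with mean
curvature vector $H=\frac12\operatorname{tr}\II$. Then
\[
\area(M)\le\frac{D^2}8\Bigl(3\int_M|H|^2-2\pi\chi(M)\Bigr).
\]
Equality holds exactly when $M$ covers a round sphere or a Veronese surface.
\end{cor}

\begin{proof}
In a tangent plane, write $\II(v,v)=H+\xi\cos2\varphi+\eta\sin2\varphi$. The
Gauss curvature is $K_M=|H|^2-|\xi|^2-|\eta|^2$. So the average of $\kappa^2$
over the unit circle is $(3|H|^2-K_M)/2$. Integrate over $M$, and apply
Gauss--Bonnet, the Cauchy--Schwarz inequality and Theorem~\ref{thm:sub}. In the
listed cases $\kappa$ is constant, so equality holds.
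\end{proof}

\appendix

\section{Background}

General references are \cite{BH99,AKP24}. Our spaces are complete.

A metric space is $\CAT(K)$ if points at distance less than $\pi/\sqrt K$ are
joined by geodesics, and geodesic triangles of perimeter less than
$2\pi/\sqrt K$ are thin. Thinness means that distances between points on the
sides do not exceed the corresponding distances in the \emph{comparison
triangle}, the triangle in $M_K$ with the same side lengths. A $\CAT(K)$ space
is $\CAT(K')$ for all $K'>K$.

Angles between geodesics exist and obey the triangle inequality. The angles of
a triangle are at most those of its comparison triangle. Equivalently, the ends
of a hinge are at least as far apart as the ends of the hinge in $M_K$ with the
same sides and angle. A local geodesic of length at most $\pi/\sqrt K$ is a
geodesic.

An arc in $M_K$ is \emph{convex} if, together with its chord, it bounds a
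convex region. A simple closed curve in $M_K$ that turns only to the left
bounds a convex region. On the unit sphere such a curve has length less than
$2\pi$, unless it is a great circle or bounds a lune.

\begin{theorem}[Majorization \cite{Re68}]
Let $\gamma$ be a closed curve of length less than $2\pi/\sqrt K$ in a
$\CAT(K)$ space $X$. There are a convex region in $M_K$, possibly degenerate,
and a $1$-Lipschitz map from it to $X$ that takes its boundary onto $\gamma$
preserving arclength.
\end{theorem}

If $\gamma$ is a polygon, then so is the boundary of the region. It has the
same edge lengths as $\gamma$, and its angles are at least those of $\gamma$.

\begin{theorem}[Gluing {\cite[II.11.1]{BH99}}]
If two $\CAT(K)$ spaces are glued along isometric complete convex subsets, the
result is $\CAT(K)$, and both spaces embed in it isometrically.
\end{theorem}

\begin{theorem}[Arm lemma \cite{AKP24}]
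Let $\tilde P$ be a convex polygonal arc in $M_K$ of length less than
$\pi/\sqrt K$. Let $P$ be a polygonal arc in a $\CAT(K)$ space with the same
edge lengths, whose angles at the interior vertices are at least those of
$\tilde P$. Then the ends of $P$ are at least as far apart as the ends of
$\tilde P$.
\end{theorem}

The arm lemma follows from majorization and Cauchy's classical lemma. A version
for curves of finite total curvature is in \cite[Theorem~1.1]{GS26}.

\end{document}
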